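\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,mathtools,url}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Zhat}{{\widehat{\ZZ}}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\Np}{{\mathrm{N}\mathfrak p}}

\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{The number of generators of an abelian variety modulo primes}
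\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a number field. For every $r \geq \lfloor 3g/2 \rfloor$, we prove that the primes $\pp$ for which $A(\F_\pp)$ can be generated by $r$ elements have the density predicted by the adelic Galois image of $A$. We decide when this density is positive, find the joint distribution of the first $\lceil g/2 \rceil$ invariant factors of $A(\F_\pp)$, and give an application to the exponent of $A(\F_\pp)$. The results are unconditional and require nothing of the endomorphisms or the Galois image of $A$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g \geq 1$ over a number field $K$. The Galois action on the torsion points of $A$ gives the adelic representation
\[ \rho_A \colon \Gal(\overline{K}/K) \longrightarrow \GL_{2g}(\Zhat). \]
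We write $G_A$ for its image and $\nu$ for the Haar probability measure on $G_A$. Throughout, $\pp$ denotes a prime of $K$ of good reduction for $A$, with residue field $\F_\pp$ of order $\Np$, and $\ell$ denotes a prime number. There are unique positive integers $d_1(\pp) \mid \cdots \mid d_{2g}(\pp)$, the \emph{invariant factors}, such that
\[ A(\F_\pp) \cong \ZZ/d_1(\pp)\ZZ \times \cdots \times \ZZ/d_{2g}(\pp)\ZZ. \]

One of the main reasons to determine $G_A$ is that it should govern how these groups vary with $\pp$. For example, Mayle and Rakvi \cite{MR} describe the adelic images of Serre curves relative to obstructions modulo $2$, and use them to evaluate the expected density of primes of cyclic reduction. To show that such a density is attained is a separate problem. The Chebotarev density theorem controls the $\ell$-part of $A(\F_\pp)$ for each fixed $\ell$, but one must also control the primes $\ell$ that are as large as a power of $\Np$.

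For an elliptic curve $E/\Q$, Serre \cite{Serre78} obtained the density of primes of cyclic reduction under the generalized Riemann hypothesis (GRH). Murty \cite{Murty} removed the hypothesis for curves with complex multiplication, and Cojocaru \cite{Coj} weakened it to a zero-free half-plane $\operatorname{Re}(s) > 3/4$ for the others. Gupta and Murty \cite{GM} found unconditionally $\gg x/(\log x)^2$ such primes up to $x$ when $\Q(E[2]) \neq \Q$. See \cite{CM} for error terms and \cite{CS} for number fields. In higher dimension, Akbary and Ghioca \cite{AG} and Virdol \cite{Virdol} studied generation by $2g-1$ elements, under GRH or for special $A$.

All of this work concerns $d_1(\pp)$, that is, the primes that split completely in a division field $K(A[\ell])$. In this paper, we go past $d_1(\pp)$. The group $A(\F_\pp)$ needs more than $r$ generators as soon as Frobenius fixes a subspace of dimension $r+1$ in some $A[\ell]$. When $r + 1 < 2g$, that subspace varies with $\pp$. Moreover, for $\Np \leq x$ the Weil bound allows $\ell$ to be of size $x^{g/(r+1)}$, which is larger than $\sqrt{x}$. Summing the error terms in the Chebotarev theorem over this range gives nothing, whether one uses a zero-free half-plane such as the one in \cite{Liu} or GRH itself.

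To state our main theorem, let $A$ be $K$-isogenous to $A_1 \times \cdots \times A_k$ with each $A_j$ simple over $K$, and set
\[ r(A) \coloneqq \sum_{j=1}^k \left\lfloor \frac{3 \dim A_j}{2} \right\rfloor, \qquad \text{so that} \qquad g \leq r(A) \leq \left\lfloor \frac{3g}{2} \right\rfloor. \]
The density that $G_A$ predicts for generation by $r$ elements is
\[ C_{A,r} \coloneqq \nu\left( \{ \sigma \in G_A : \dim_{\F_\ell} A[\ell]^\sigma \leq r \text{ for all } \ell \} \right). \]

\begin{theorem} \label{T:Main}
Let $A/K$ be an abelian variety and let $r \geq r(A)$ be an integer. As $x \to \infty$,
\[ \#\{ \pp : \Np \leq x \text{ and } A(\F_\pp) \text{ can be generated by } r \text{ elements} \} = (C_{A,r} + o(1)) \frac{x}{\log x}. \]
Moreover, the following are equivalent.
\begin{enumerate}
\item \label{I:pos} $C_{A,r} > 0$.
\item \label{I:elt} Some $\sigma \in G_A$ satisfies $\dim A[\ell]^\sigma \leq r$ for all $\ell$.
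\item \label{I:one} The group $A(\F_\pp)$ can be generated by $r$ elements for at least one $\pp \nmid 2 \operatorname{disc}(K)$.
\end{enumerate}
\end{theorem}

For $g = r = 1$, the formula is Serre's, with GRH removed. For each $g \geq 3$, the theorem includes values $r < 2g-1$. To our knowledge, these cases were not known for general $A$ even under GRH.

Theorem \ref{T:Main} comes from a limit law. For $\sigma \in G_A$, let the Smith normal form of $\sigma - 1$ over $\ZZ_\ell$ have diagonal entries $\ell^{e_i(\ell)}$, where $0 \leq e_1(\ell) \leq \cdots \leq e_{2g}(\ell) \leq \infty$. Define the supernatural numbers $d_i(\sigma) \coloneqq \prod_\ell \ell^{e_i(\ell)}$.

\begin{theorem} \label{T:Law}
Let $s \coloneqq 2g - r(A)$, so that $s \geq \lceil g/2 \rceil$. Then $d_1(\sigma), \ldots, d_s(\sigma)$ are integers for $\nu$-almost all $\sigma$. For every set $\mathcal{E}$ of $s$-tuples of positive integers, the primes $\pp$ with $(d_1(\pp), \ldots, d_s(\pp)) \in \mathcal{E}$ have natural density
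\[ \nu\left( \{ \sigma \in G_A : (d_1(\sigma), \ldots, d_s(\sigma)) \in \mathcal{E} \} \right). \]
\end{theorem}

The main input is an inequality of Brun--Titchmarsh type. It saves a power of $n$ whenever Frobenius fixes at least $n^{g+\varepsilon}$ of the $n^{2g}$ points of $A[n]$, and it holds with no relation between $n$ and $x$.

\begin{theorem} \label{T:BT}
There is a constant $c$, depending only on $A/K$, such that for every integer $n \geq 2$ and all real numbers $\lambda \geq 1$ and $x \geq 2$,
\[ \sum_{\substack{\Np \leq x \\ \#A(\F_\pp)[n] \geq (n\lambda)^g}} \log \Np \leq c \, \frac{x \log n}{\lambda^2}. \]
\end{theorem}

The proof compares the homomorphism $z \mapsto (nz, z)$ from $A$ to $A \times A$ with the homomorphism $z \mapsto (nz, z - \pi z)$, where $\pi$ is the Frobenius endomorphism modulo $\pp$. The two agree at the origin to order $\Np$. The first is an embedding and does not depend on $\pp$. The second has kernel $A(\F_\pp)[n]$, so its image has small degree when this group is large. Consequently a single matrix of Taylor coefficients, which has full rank in characteristic zero, loses half of its rank modulo every sufficiently large prime in the sum. Only the order of $A(\F_\pp)[n]$ enters, and not its position in $A[n]$. This is what allows the fixed subgroup to vary with $\pp$.

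The tools come from transcendence theory. We use an interpolation determinant in the sense of Laurent \cite{Laurent} and Philippon's zero estimate \cite{Phi}. Zero estimates on products of abelian varieties are familiar from the isogeny bounds of Masser and W\"ustholz \cite{MW}. The inseparability of Frobenius is the basis of Stepanov's method \cite{Bombieri}, and the study of a formal subgroup through its reductions modulo many primes goes back to the Chudnovskys \cite{CC} and Bost \cite{Bost}.

We prove Theorem \ref{T:BT} in Section \ref{S:BT} and deduce Theorems \ref{T:Main} and \ref{T:Law} in Section \ref{S:Law}. Our argument does not give an asymptotic for $r < r(A)$; see Remark \ref{R:limit}. Section \ref{S:App} treats the exponent of $A(\F_\pp)$ and averages of invariant factors, and Section \ref{S:Ex} contains examples.

\section{Primes with many rational torsion points} \label{S:BT}

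In this section, we prove Theorem \ref{T:BT}. The constants $c_1, c_2, \ldots$ and all implied constants depend only on $A/K$ and on the following choices, which we make once.

Fix a very ample line bundle $L$ on $A$ whose complete linear system gives a projectively normal embedding $A \subseteq \mathbb{P}^N$. Put $\chi \coloneqq h^0(A,L) = (L^g)/g!$. Choose coordinates $X_0, \ldots, X_N$ such that the origin is $[1:0:\cdots:0]$ and the first $g$ of the functions $x_i \coloneqq X_i/X_0$, $1 \leq i \leq N$, are local parameters there. Let $S$ be a finite set of primes of $K$ such that the closure of $A$ in $\mathbb{P}^N$ over $\OO_{K,S}$ is an abelian scheme, with parameters $x_1, \ldots, x_g$ along its zero section.

In these parameters, the expansions of the $x_i$ and of the formal group law have coefficients in $\OO_{K,S}$ and no constant terms. For each $v \in S$, they converge $v$-adically near the origin, so their coefficients grow at most geometrically. We therefore pass to parameters $t_i \coloneqq x_i/c_0$, $1 \leq i \leq g$, for a sufficiently divisible positive integer $c_0$. This multiplies the coefficients of degree $e$ by $c_0^e$ in the $x_i$ and by $c_0^{e-1}$ in the group law, and so makes all of them integral. Add the primes dividing $c_0$ to $S$. Writing $\mathbf{x}(t) = (x_1(t), \ldots, x_N(t))$, and $[n]t$ for multiplication by $n$ in the formal group, we now have
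\begin{equation} \label{E:integral}
\mathbf{x}([n]t) \in \OO_K[[t]]^N \qquad \text{for every } n \geq 1.
\end{equation}

\subsection{A matrix of Taylor coefficients}

Let $n, a, b, T$ be positive integers, and let $p_1, p_2$ be the projections of $A \times A$. Define
\[ M \coloneqq p_1^* L^{\otimes a} \otimes p_2^* L^{\otimes b} \qquad \text{and} \qquad D \coloneqq h^0(A \times A, M) = \chi^2 (ab)^g. \]
By projective normality, $H^0(A \times A, M)$ has a basis $F_1, \ldots, F_D$ consisting of monomials of bidegree $(a,b)$ in the coordinates $X_i$ and $Y_i$ of the two factors. Consider the embedding
\[ \iota \colon A \longrightarrow A \times A, \qquad z \longmapsto (nz, z). \]
For a form $F$ of bidegree $(a,b)$, the expansion of $\iota^*(F/X_0^aY_0^b)$ at the origin is
\[ F^\sharp(t) \coloneqq F\bigl(1, \mathbf{x}([n]t); 1, \mathbf{x}(t)\bigr). \]
Let $\mathcal{J} = \mathcal{J}(n,a,b,T)$ be the matrix with $D$ rows whose $i$th row lists the coefficients of $F_i^\sharp$ in total degree less than $T$.

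\begin{lemma} \label{L:size}
The entries of $\mathcal{J}$ lie in $\OO_K$, and their absolute values under every embedding $K \hookrightarrow \CC$ are at most $(c_1 n)^T$.
\end{lemma}
\begin{proof}
Integrality follows from \eqref{E:integral}. Fix an embedding, and let $\exp \colon \CC^g \to A(\CC)$ be the exponential map. Choose a ball $U$ centered at $0$ on which each $x_i \circ \exp$ is holomorphic and bounded by $1$. The map $t \circ \exp$ has a local inverse $z(t)$, and $z(t) = O(\|t\|)$. Hence there is $c_1 \geq 1$, independent of $n$, such that $z(t)$ and $nz(t)$ lie in $U$ on the polydisc $\max_i |t_i| \leq (c_1n)^{-1}$. Each $F_i$ is a monomial, so $|F_i^\sharp| \leq 1$ on this polydisc. Cauchy's inequalities give the bound.
\end{proof}

\subsection{The rank in characteristic zero}

We use the following case of Philippon's zero estimate, in which vanishing is imposed at the origin only. Fix an embedding $K \hookrightarrow \CC$. For a subvariety $B$ of $(A \times A)_\CC$, write $\deg_M B \coloneqq (M^{\dim B} \cdot B)$.

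\begin{theorem}[Philippon {\cite[Th\'eor\`eme 2.1]{Phi}}] \label{T:Phi}
There is a constant $c_2$, depending only on the embedding of $A$, with the following property. Let $W$ be a subspace of $\Lie (A \times A)_\CC$ and let $T_0 \geq 0$ be an integer. Suppose that a form of bidegree $(a,b)$ is not identically zero on $A \times A$, and vanishes at the origin to order at least $2gT_0 + 1$ along $W$. Then there is an abelian subvariety $B \subsetneq (A \times A)_\CC$ such that
\[ \binom{T_0 + h}{h} \deg_M B \leq c_2 \deg_M (A \times A), \qquad \text{where } h \coloneqq \dim W - \dim(W \cap \Lie B). \]
\end{theorem}

To apply it, we need to know that an abelian subvariety meeting $\iota(A)$ in large dimension has large degree.

\begin{lemma} \label{L:degree}
Assume that $b \leq n^2$. Let $B \subsetneq (A \times A)_\CC$ be an abelian subvariety and let $j \coloneqq \dim (B \cap \iota(A))$. Then $\deg_M B \geq (ab)^j$. If $j = g$, then $\deg_M B \geq (ab)^g n^2/b$.
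\end{lemma}
\begin{proof}
There is an abelian subvariety $A' \subseteq A_\CC$ of dimension $j$ with $\iota(A') \subseteq B$. Let $B_1 \coloneqq p_1(B)$, let $B_2$ be the kernel of $p_1|_B$, and put $e \coloneqq \dim B_1$ and $f \coloneqq \dim B_2$. Since $B_1 \supseteq nA' = A'$, we have $e \geq j$. The group $B_2$ contains $\iota(A'[n])$, which has order $n^{2j}$. Its identity component has only $n^{2f}$ points killed by $n$. Thus $B_2$ has at least $n^{2\max(j-f,0)}$ components.

Put $L_i \coloneqq p_i^*L$. These classes are nef, so every term in the expansion of $((aL_1 + bL_2)^{e+f} \cdot B)$ is nonnegative. The fibers of $B \to B_1$ are translates of $B_2$, and $L_2$ is ample on them. Keeping one term and using the projection formula, we obtain
\[ \deg_M B \geq a^e b^f (L^e \cdot B_1)(L_2^f \cdot B_2) \geq a^j b^f n^{2\max(j-f,0)}. \]
As $1 \leq b \leq n^2$, the right side is at least $(ab)^j$. If $j = g$, then $e = g$, and $f \leq g-1$ because $B$ is proper. The right side then equals $(ab)^g (n^2/b)^{g-f}$, which gives the second claim.
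\end{proof}

\begin{proposition} \label{P:char0}
There is an integer $c_3 \geq 1$ such that if $n^2 \geq c_3 b$ and $T \geq c_3 ab$, then $\mathcal{J}$ has rank $D$.
\end{proposition}
\begin{proof}
Suppose that the rows are dependent. Then some nonzero $F \in H^0(A \times A, M)$ has $F^\sharp$ vanishing to order at least $T$. The $t_i$ are local coordinates and $\iota$ commutes with the exponential maps, so $F$ vanishes to order at least $T$ along the $g$-dimensional space $W \coloneqq \Lie \iota(A)$. Apply Theorem \ref{T:Phi} with $T_0 \coloneqq \lfloor (T-1)/(2g) \rfloor$. In characteristic zero, $\dim(W \cap \Lie B)$ is the integer $j$ of Lemma \ref{L:degree}. Since $\deg_M(A \times A) = (2g)!\,\chi^2(ab)^g$, we get
\[ \binom{T_0 + g - j}{g-j} \deg_M B \ll (ab)^g. \]
If $j < g$, then Lemma \ref{L:degree} yields $T_0 \ll ab$. If $j = g$, it yields $n^2 \ll b$. Both are impossible when $c_3$ is large enough.
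\end{proof}

\subsection{The rank modulo a prime}

We now bring in the Frobenius endomorphism.

\begin{proposition} \label{P:charp}
Let $\pp \notin S$ be a prime of norm $q \geq T$. The rank of $\mathcal{J}$ modulo $\pp$ is at most
\[ \frac{\chi \, (an^2 + 4qb)^g}{\#A(\F_\pp)[n]}. \]
\end{proposition}
\begin{proof}
We work over $\F_\pp$ and keep the names $A$, $L$, $M$, and $\iota$ for the reductions. Let $\pi$ be the $q$-power Frobenius endomorphism of $A$, and define
\[ \varphi \coloneqq (n, 1 - \pi) \colon A \longrightarrow A \times A. \]
The kernel of $1 - \pi$ is the constant group scheme $A(\F_\pp)$. Therefore $\varphi$ is an isogeny of degree $\#A(\F_\pp)[n]$ onto an abelian subvariety $C \subseteq A \times A$ of dimension $g$.

The difference $\iota - \varphi = (0,\pi)$ vanishes on the subscheme
\[ Z \coloneqq \ker \pi = \Spec \F_\pp[[t]]/(t_1^q, \ldots, t_g^q). \]
Hence $\iota|_Z = \varphi|_Z$ factors through $C$. It follows that the linear map taking a section $F$ of $M$ to the class of $F^\sharp$ modulo $(t_1^q, \ldots, t_g^q)$ factors through restriction to $H^0(C, M|_C)$. Because $q \geq T$, this class determines all coefficients of total degree less than $T$. So the rank in question is at most $h^0(C, M|_C)$. By the Riemann--Roch and vanishing theorems for ample line bundles on abelian varieties \cite[\S 16]{Mumford},
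\begin{equation} \label{E:RR}
h^0(C, M|_C) = \frac{(M^g \cdot C)}{g!} = \frac{((\varphi^*M)^g)}{g! \, \#A(\F_\pp)[n]}.
\end{equation}

It remains to bound the numerator. We write numerical classes additively. The class of $\alpha^*L$ is a quadratic function of the endomorphism $\alpha$, by the theorem of the cube \cite[\S 6]{Mumford}. Also $\pi^*L \equiv qL$. Thus
\[ (1-\pi)^*L + (1+\pi)^*L \equiv 2(1+q)L, \]
and so
\[ \varphi^*M + b\,(1+\pi)^*L \equiv \bigl(an^2 + 2(1+q)b\bigr)L. \]
Both classes on the left are nef. Hence $((\varphi^*M)^g) \leq (an^2 + 4qb)^g (L^g)$, and \eqref{E:RR} completes the proof.
\end{proof}

\subsection{The determinant}

We choose $a$ and $b$ so that the bound of Proposition \ref{P:charp} is at most $D/2$.

\begin{proof}[Proof of Theorem \ref{T:BT}]
Let $\mathcal{P}$ be the set of primes in the sum, which we may assume is nonempty. For $\pp \in \mathcal{P}$, the order of $A(\F_\pp)[n]$ is at most $n^{2g}$. By the Weil bound, it is also at most $(1 + \sqrt{x})^{2g} \leq (4x)^g$. Therefore
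\begin{equation} \label{E:range}
\lambda \leq n \qquad \text{and} \qquad n\lambda \leq 4x.
\end{equation}
If $n < 11c_3$, then $\lambda$ is bounded, and the theorem follows from Chebyshev's estimate $\sum_{\Np \leq x} \log \Np \ll x$. So assume that $n \geq 11c_3$, and set
\[ a \coloneqq \left\lceil \frac{10x}{n\lambda} \right\rceil, \qquad b \coloneqq \left\lceil \frac{10n}{\lambda} \right\rceil, \qquad T \coloneqq c_3 ab. \]
By \eqref{E:range}, we have $a \leq 14x/(n\lambda)$ and $b \leq 11n/\lambda$. In particular,
\begin{equation} \label{E:T}
T \ll x/\lambda^2 \qquad \text{and} \qquad c_3 b \leq n^2.
\end{equation}
By Proposition \ref{P:char0}, the matrix $\mathcal{J}$ has a nonzero $D \times D$ minor $\Delta \in \OO_K$. Lemma \ref{L:size} and the bound $\log D \ll T$ give
\begin{equation} \label{E:upper}
\log |\mathrm{N}_{K/\Q}(\Delta)| \leq [K:\Q] \, D \bigl( \log D + T \log(c_1n) \bigr) \ll DT \log n.
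\end{equation}

Let $\mathcal{P}'$ consist of the primes $\pp \in \mathcal{P}$ with $\pp \notin S$ and $\Np \geq T$. Our choice of $a$ and $b$ gives
\[ \frac{an^2 + 4xb}{n\lambda} = a \cdot \frac{n}{\lambda} + 4b \cdot \frac{x}{n\lambda} \leq \frac{ab}{10} + \frac{4ab}{10} = \frac{ab}{2}. \]
By Proposition \ref{P:charp}, the rank of $\mathcal{J}$ modulo any $\pp \in \mathcal{P}'$ is at most $\chi (ab/2)^g \leq D/2$. The Smith normal form over the localization of $\OO_K$ at $\pp$ then shows that $\operatorname{ord}_\pp(\Delta) \geq D/2$. Hence
\[ \frac{D}{2} \sum_{\pp \in \mathcal{P}'} \log \Np \leq \log |\mathrm{N}_{K/\Q}(\Delta)|. \]
By \eqref{E:upper}, the primes of $\mathcal{P}'$ contribute $O(T \log n)$ to the sum in the theorem. The remaining primes of $\mathcal{P}$ contribute $O(T)$, by Chebyshev's estimate. The theorem now follows from \eqref{E:T}.
\end{proof}

\section{Distribution of the invariant factors} \label{S:Law}

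In this section, we prove Theorems \ref{T:Main} and \ref{T:Law}. We first record what the Chebotarev density theorem gives at a fixed level $m$. For $\sigma \in G_A$, the invariant factors of $A[m]^\sigma$ are the integers $\gcd(d_i(\sigma), m)$. Those of $A(\F_\pp)[m]$ are the integers $\gcd(d_i(\pp), m)$. If $\pp \nmid m$, then reduction identifies these two groups for $\sigma = \rho_A(\Frob_\pp)$. Thus, for any set $\mathcal{E}$ of $2g$-tuples,
\begin{equation} \label{E:Cheb}
\text{the density of } \{ \pp : (\gcd(d_i(\pp), m))_i \in \mathcal{E} \} \text{ is } \nu\left( \{ \sigma : (\gcd(d_i(\sigma), m))_i \in \mathcal{E} \} \right).
\end{equation}

\subsection{Reduction to a finite modulus}

For $1 \leq i \leq \lceil g/2 \rceil$, define
\[ \eta_i \coloneqq 1 - \frac{2(i-1)}{g} > 0. \]

\begin{proposition} \label{P:tail}
Let $1 \leq i \leq \lceil g/2 \rceil$. Uniformly for $n \geq 2$ and $x \geq 2$,
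\[ \#\{ \pp : \Np \leq x \text{ and } n \mid d_i(\pp) \} \ll \frac{\log n}{n^{1 + \eta_i}} \cdot \frac{x}{\log x}. \]
\end{proposition}
\begin{proof}
If $n \mid d_i(\pp)$, then $\#A(\F_\pp)[n] \geq n^{2g+1-i} = (n\lambda)^g$ with $\lambda \coloneqq n^{(g+1-i)/g}$. Here $\lambda^2 = n^{1+\eta_i}$. Theorem \ref{T:BT} holds for every $x \geq 2$, so the claim follows by partial summation.
\end{proof}

This bound is summable over $n$, so a single modulus accounts for nearly all primes. Recall that $s = 2g - r(A)$.

\begin{lemma} \label{L:tight}
For every $\varepsilon > 0$, there is a positive integer $m$ such that the set $\{ \pp : d_s(\pp) \nmid m \}$ has upper density at most $\varepsilon$ and $\nu(\{ \sigma : d_s(\sigma) \nmid m \}) \leq \varepsilon$.
\end{lemma}
\begin{proof}
Let $A' \coloneqq A_1 \times \cdots \times A_k$ and $g_j \coloneqq \dim A_j$. Apply Proposition \ref{P:tail} to each $A_j$ with $i = \lceil g_j/2 \rceil$, and sum over $n > y$. For a large enough integer $y$, the following then holds outside a set of primes of upper density at most $\varepsilon$: for every $j$, the $\lceil g_j/2 \rceil$th invariant factor of $A_j(\F_\pp)$ is at most $y$. For such $\pp$, the group $y! \, A_j(\F_\pp)$ can be generated by $2g_j - \lceil g_j/2 \rceil = \lfloor 3g_j/2 \rfloor$ elements. Hence $y! \, A'(\F_\pp)$ can be generated by $r(A)$ elements.

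Choose $K$-isogenies $\psi \colon A \to A'$ and $\psi' \colon A' \to A$ such that $\psi'\psi$ is multiplication by a positive integer $u$, and let $m \coloneqq u \cdot y!$. Then
\[ mA(\F_\pp) \subseteq \psi'\bigl( y! \, A'(\F_\pp) \bigr). \]
Passing to a subgroup or a quotient of a finite abelian group does not increase the number of generators. So $mA(\F_\pp)$ can be generated by $r(A) = 2g - s$ elements, which says exactly that $d_s(\pp) \mid m$.

For the second claim, the set $\{ \sigma : d_s(\sigma) \nmid m \}$ is the increasing union over $w \geq 1$ of the sets $\{ \sigma : \gcd(d_s(\sigma), w!) \nmid m \}$. Each of these has measure at most $\varepsilon$, by \eqref{E:Cheb} and the first claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Law}]
Lemma \ref{L:tight} shows that $d_s(\sigma)$ is almost surely an integer, and so are its divisors $d_1(\sigma), \ldots, d_{s-1}(\sigma)$. Given $\varepsilon > 0$, take $m$ as in the lemma. Replacing $d_i$ by $\gcd(d_i, m)$ for $i \leq s$ changes the tuple $(d_1, \ldots, d_s)$ only on a set of primes of upper density at most $\varepsilon$, and only on a subset of $G_A$ of measure at most $\varepsilon$. By \eqref{E:Cheb}, the upper and lower densities of the set in the theorem are therefore within $2\varepsilon$ of the stated measure. Now let $\varepsilon \to 0$.
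\end{proof}

\subsection{The number of generators}

The positivity criterion uses two further facts.

\begin{lemma} \label{L:Weil}
If $\tau \in \Gal(\overline{K}/K)$ acts nontrivially on the $\ell$th roots of unity, then $\dim A[\ell]^\tau \leq g$.
\end{lemma}
\begin{proof}
A polarization gives a nondegenerate alternating form on the rational $\ell$-adic Tate module. The element $\tau$ scales this form by its cyclotomic character $\kappa \in \ZZ_\ell^\times$. Hence the multiset of eigenvalues of $\tau$ is stable under $\alpha \mapsto \kappa/\alpha$, and this remains true modulo $\ell$. On $A[\ell]$, the distinct elements $1$ and $\kappa$ of $\F_\ell$ thus occur as eigenvalues with the same multiplicity, which is at most $g$.
\end{proof}

\begin{theorem}[Serre {\cite[Th\'eor\`eme 1 and \S 3.1]{Serre13}}] \label{T:indep}
The group $G_A$ contains an open subgroup of the form $\prod_\ell U_\ell$, where each $U_\ell$ is a closed subgroup of $\GL_{2g}(\ZZ_\ell)$.
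\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:Main}]
All of the assertions are trivial if $r \geq 2g$. Otherwise $i \coloneqq 2g - r$ satisfies $1 \leq i \leq s$. The group $A(\F_\pp)$ can be generated by $r$ elements if and only if $d_i(\pp) = 1$. Likewise $\dim A[\ell]^\sigma \leq r$ if and only if $\ell \nmid d_i(\sigma)$. So the asymptotic formula is a case of Theorem \ref{T:Law}. It shows that \eqref{I:pos} implies \eqref{I:one}.

Assume \eqref{I:one}, and let $p$ be the residue characteristic of $\pp$. The inertia group at $\pp$ maps onto $\F_p^\times$ under the mod $p$ cyclotomic character, because $\pp$ is unramified over $\Q$. As $p$ is odd, we may choose a lift $\tau$ of Frobenius in a decomposition group at $\pp$ that acts nontrivially on the $p$th roots of unity. Lemma \ref{L:Weil} gives $\dim A[p]^\tau \leq g \leq r$. For $\ell \neq p$, the space $A[\ell]^\tau \cong A(\F_\pp)[\ell]$ has dimension at most $r$ by assumption. This proves \eqref{I:elt}.

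Finally, let $\sigma$ be as in \eqref{I:elt} and let $U = \prod_\ell U_\ell$ be as in Theorem \ref{T:indep}. For $\tau$ uniformly distributed in the coset $\sigma U$, the events $\ell \mid d_i(\tau)$ are independent. Let $\beta_\ell$ be their probabilities. Each $\beta_\ell$ is less than $1$, since the event fails when $\tau \equiv \sigma \pmod{\ell}$. By Theorem \ref{T:Law}, almost surely only finitely many of the events occur. The second Borel--Cantelli lemma then forces $\sum_\ell \beta_\ell < \infty$. Therefore
\[ C_{A,r} \geq \frac{1}{[G_A : U]} \prod_\ell (1 - \beta_\ell) > 0, \]
which is \eqref{I:pos}.
\end{proof}

\begin{remark} \label{R:limit}
For $g \leq r < 2g$, Theorem \ref{T:BT} shows that the proportion of primes up to $x$ with $\dim A(\F_\pp)[\ell] > r$ is $O(\ell^{-2(r+1-g)/g} \log \ell)$, uniformly in $x$. This is summable over $\ell$ exactly when $r + 1 > 3g/2$, which explains the threshold. For $r < r(A)$, equation \eqref{E:Cheb} still shows that the upper density in Theorem \ref{T:Main} is at most $C_{A,r}$. We do not prove the matching lower bound. In particular, we do not settle the question of cyclicity itself when $g \geq 2$.
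\end{remark}

\section{An application} \label{S:App}

The exponent of $A(\F_\pp)$ is $d_{2g}(\pp)$, and the Weil bound gives $d_{2g}(\pp) \geq \sqrt{\Np} - 1$. For an elliptic curve over $\Q$ and any function $\xi$ tending to infinity, Duke \cite{Duke} showed that the exponent is at least $p/\xi(p)$ for almost all $p$, assuming GRH in the absence of complex multiplication. We can improve on the square root in every dimension.

\begin{corollary} \label{C:exponent}
Let $\xi$ be a positive function tending to infinity. For a set of primes $\pp$ of density $1$,
\[ d_{2g}(\pp) \geq \frac{(\Np)^{g/r(A)}}{\xi(\Np)} \geq \frac{(\Np)^{2/3}}{\xi(\Np)}. \]
\end{corollary}
\begin{proof}
Given $\varepsilon > 0$, take $m$ as in Lemma \ref{L:tight}. Outside a set of upper density at most $\varepsilon$,
\[ (\sqrt{\Np} - 1)^{2g} \leq \#A(\F_\pp) \leq m^s \, d_{2g}(\pp)^{r(A)}. \]
The claimed inequality holds for all but finitely many of these primes, and $\varepsilon$ is arbitrary.
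\end{proof}

At the other end of the chain of invariant factors, we can average unbounded functions.

\begin{corollary} \label{C:average}
Let $1 \leq i \leq \lceil g/2 \rceil$, and let $f \colon \ZZ_{>0} \to \CC$ satisfy $f(n) = O(n^\alpha)$ for some $\alpha < \eta_i$. Then
\[ \lim_{x \to \infty} \frac{\log x}{x} \sum_{\Np \leq x} f(d_i(\pp)) = \sum_{n \geq 1} f(n) \, \nu(\{ \sigma : d_i(\sigma) = n \}), \]
and the series converges absolutely.
\end{corollary}
\begin{proof}
Group the primes by the value $n = d_i(\pp)$. By Theorem \ref{T:Law}, the contribution of each $n$ tends to the corresponding term on the right. By Proposition \ref{P:tail}, for $n \geq 2$ it is $O(n^{\alpha - 1 - \eta_i} \log n)$ uniformly in $x$. The result follows by dominated convergence.
\end{proof}

Taking $f$ to be the divisor function gives the analogue of the Titchmarsh divisor problem of \cite{AG} for each of $d_1(\pp), \ldots, d_{\lceil g/2 \rceil}(\pp)$. The endpoint $i = 1$, $f(n) = n$ is Kowalski's splitting problem \cite[Problem 3.1]{Kowalski}, which the corollary does not reach.

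\section{Some examples} \label{S:Ex}

\begin{example}
Let $E/K$ be an elliptic curve. Then $\nu(\{ \sigma : n \mid d_1(\sigma) \}) = 1/[K(E[n]):K]$. This is $O(n^{-2} \log n)$ for $n \geq 2$, by Proposition \ref{P:tail} and \eqref{E:Cheb}. Inclusion--exclusion gives
\[ C_{E,1} = \sum_{n \geq 1} \frac{\mu(n)}{[K(E[n]):K]}. \]
For $K = \Q$, this is the cyclicity constant studied in \cite{MR}. By Theorem \ref{T:Main}, it is the density of the primes of cyclic reduction.
\end{example}

\begin{example}
Zywina \cite{Zywina} exhibited a plane quartic over $\Q$ whose Jacobian $J$ has $G_J = \GSp_6(\Zhat)$. Theorem \ref{T:Main} applies with $r = 4$. An element of $\GSp_6(\F_\ell)$ that fixes a subspace of dimension $5$ pointwise is symplectic, by Lemma \ref{L:Weil}. It is therefore the identity or one of the $\ell^6 - 1$ transvections. Since
\[ \#\GSp_6(\F_\ell) = \ell^9 (\ell-1)(\ell^2-1)(\ell^4-1)(\ell^6-1), \]
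the primes $p$ for which $J(\F_p)$ can be generated by four elements have density
\[ \prod_\ell \left( 1 - \frac{1}{\ell^3(\ell-1)(\ell^2-1)(\ell^4-1)(\ell^6-1)} \right) \approx 0.999956. \]
\end{example}

\begin{example}
Positivity can be checked without knowing $G_A$. Let $g \geq 2$, let $f \in \ZZ[X]$ be monic of degree $2g+1$ with discriminant prime to $3$, and let $J$ be the Jacobian of $Y^2 = f(X)$. Then $J$ has good reduction at $3$. Modulo $3$, the polynomial $f$ has at most three linear factors, and hence $\omega \leq g + 2$ irreducible factors in all. So
\[ \dim J(\F_3)[2] = \omega - 1 \leq g + 1 \leq \lfloor 3g/2 \rfloor. \]
We also have $\dim J(\F_3)[\ell] \leq g$ for every odd $\ell$. For $\ell = 3$ this is the bound on the $p$-rank, and for $\ell \geq 5$ it follows from Lemma \ref{L:Weil} because $3 \not\equiv 1 \pmod{\ell}$. Thus condition \eqref{I:one} of Theorem \ref{T:Main} holds at the prime $3$. We conclude that $J(\F_p)$ can be generated by $\lfloor 3g/2 \rfloor$ elements for a set of primes $p$ of positive density.
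\end{example}

\end{document}
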